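\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\cof}{\operatorname{cofib}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{Splitting of the Khovanov Homotopy Type Above the Bridge Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

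\begin{document}
\maketitle

\begin{abstract}
We prove that the Khovanov homotopy type of a link of bridge number $n$ becomes a wedge of Moore spectra once $(n+1)!$ is inverted, however many crossings the link has. At every prime $p$, its Morava $K$-theory of height $h$ reduces to mod $p$ Khovanov homology as soon as $p^h>n$. In particular, away from the primes up to $n+1$, the spectra of the $(n,m)$ torus links and Willis's limiting spectrum are determined by Khovanov homology. As an application, Steenrod operations give lower bounds for the bridge number and the trunk of a link, and these bounds can be arbitrarily large.
\end{abstract}

\section{Introduction}

Lipshitz and Sarkar \cite{LS} refined the Khovanov homology \cite{Khov} of a link $L$ to a finite spectrum $\chi(L)=\bigvee_j\chi^j(L)$, with $\tilde H^i(\chi^j(L))=Kh^{i,j}(L)$. The simplest spectrum with given cohomology is a wedge of Moore spectra, and a basic problem is to understand how far $\chi(L)$ can be from one. Alternating links give wedges of Moore spectra because their homology is thin \cite{LS}. The torus knot $T(3,4)$ does not \cite{LS2}, and every Steenrod square is non-zero for some link \cite{LLS20}. In their survey \cite{LS18}, Lipshitz and Sarkar ask whether there are non-obvious restrictions on the spectra that occur.

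Torus links have been the main test case. Willis \cite{Wil} proved that for fixed $n$ the spectra of $T(n,m)$ stabilize to a limit $\chi(T(n,\infty))$. He asked \cite[Question 1.5]{Wil} for a description of this limit to accompany the conjecture of Gorsky, Oblomkov and Rasmussen \cite{GOR} on its homology. He settled the case $n=2$. The case $n=3$ was begun by Lobb, Orson and Sch\"utz \cite{LOS} and completed by Stoffregen and Willis \cite{SW}, who leave general $n$ open.

We show that, outside a finite set of primes depending only on $n$, the limit is the simplest spectrum it could be. The same holds for every link that can be swept out using at most $2n$ strands at a time. Recall that the \emph{trunk} of $L$ \cite{Oza} is the minimum, over all Morse positions of $L$, of the largest number of points in which a regular horizontal plane meets $L$. A link of bridge number or braid index at most $n$ has trunk at most $2n$.

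\begin{theorem}\label{main}
Let $L$ be a link of trunk at most $2n$. After inverting $(n+1)!$, each $\chi^j(L)$ is a wedge of Moore spectra. There is one sphere $S^i$ for each summand $\Z$, and one Moore spectrum $S^{i-1}\cup_m e^i$ for each summand $\Z/m$, in a decomposition of $Kh^{i,j}(L)$ into cyclic groups.
\end{theorem}

The remaining primes are also constrained. Write $K(h)$ for Morava $K$-theory at $p$, and $k(h)$ for its connective cover.

\begin{theorem}\label{morava}
Let $L$ be a link of trunk at most $2n$. Let $p$ be any prime, and let $h\geq1$ satisfy $p^h>n$.
\begin{enumerate}
\item The $k(h)$-module $k(h)\wedge\chi^j(L)$ is free, and
\[K(h)^*(\chi^j(L))\cong Kh^{*,j}(L;\F_p)\otimes\F_p[v_h^{\pm1}].\]
\item A Milnor basis element of the Steenrod algebra acts as zero on $Kh(L;\F_p)$ whenever its dual monomial involves a generator of degree greater than $2p^h-2$. In particular $Q_i=0$ for all $i\geq h$.
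\end{enumerate}
\end{theorem}

\begin{corollary}\label{torus}
The conclusions of Theorems \ref{main} and \ref{morava} hold for $T(n,m)$ for all $m$, including $m=\infty$. Thus $\chi(T(n,\infty))[1/(n+1)!]$ is determined by the stable Khovanov homology.
\end{corollary}

\begin{corollary}\label{bridge}
Let $L$ be a link.
\begin{enumerate}
\item If $p$ is odd and $P^1\neq0$ on $Kh(L;\F_p)$, then $L$ has trunk at least $2(p-1)$ and bridge number at least $p-1$.
\item Let $h\geq1$. If $Q_h\neq0$ on $Kh(L;\F_p)$, or if $\chi(L)_{(p)}$ has a non-trivial $K(h)$-acyclic wedge summand, then $L$ has trunk at least $2p^h$ and bridge number at least $p^h$.
\item If a suspension of $\R P^m$ is a wedge summand of $\chi(L)$, then the trunk of $L$ exceeds $m/2$.
\end{enumerate}
\end{corollary}

For every $p$ and $h$ there are knots on which these operations are non-zero (Proposition \ref{examples}). So the bounds can be arbitrarily large, and the thresholds in both theorems must grow with $n$. Theorem \ref{tree} extends Theorem \ref{main} to diagrams that are narrow in a tree-like sense. For example, every arborescent link splits at every prime $p\geq7$.

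The idea of the proof is to scan $L$ one crossing at a time, keeping the spectral invariant of the tangle filtered by its $\delta$-grading. On $2n$ points, an attaching map coming from the arc ring never lowers $\delta$ in a minimal complex. An attaching map involving the $t$-th stable stem lowers $\delta$ by at least $t+1-2n$. A new crossing blurs the filtration by only one step. If the low stems vanish, the blur is too small to hide an attaching map of the second kind, so the filtration can be repaired before the next crossing. When the link closes up, the filtration splits.

\begin{remark}
A spectrum whose homology occupies a short range of degrees splits at large primes for trivial reasons, and this is the argument used for thin links in \cite{LS}. It does not apply here. Disjoint unions of trefoils have trunk $4$, yet they carry $Sq^k$ for arbitrarily large $k$, by the K\"unneth theorem of \cite{LLS20}. The same links show that Theorem \ref{morava}(2) cannot be improved to the vanishing of all operations of high degree.

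Playing a homological dimension against a gap in homotopy groups is an idea from the algebraicity theorems of Bousfield \cite{Bou} and Franke \cite{Fra}. Our filtration lifts the $t$-structure of linear complexes familiar from Koszul duality \cite{BGS}, and the scanning procedure follows Bar-Natan \cite{BN}. Bounds on bridge number of a different nature, from torsion orders in knot Floer homology, appear in \cite{JMZ}.
\end{remark}

\begin{question}
We do not compute the homology of $T(n,\infty)$, and we do not determine its homotopy type at primes $p\leq n+1$. Is it a wedge of Moore spectra at every odd prime? Also, our threshold is optimal for modules over the spectral arc algebra (Example \ref{sharp}), but we do not know whether it is optimal for links. How fast does the least trunk of a link with $P^1\neq0$ grow with $p$?
\end{question}

Section 2 recalls the tangle spectra and proves a splitting lemma for ring spectra with a gap. Section 3 introduces the filtration and bounds the effect of elementary tangles on it. Theorems \ref{main} and \ref{morava} are proved in Section 4, and the tree-like version in Section 5. Section 6 constructs the examples, and Section 7 deduces the corollaries.

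\section{The Khovanov homotopy type of tangles}

\subsection{Basic Definitions and Properties}

We work in stable $\infty$-categories, so all smash products and mapping spectra are derived. The symbol $\{j\}$ raises the $q$-degree by $j$. Let $B_n$ be the set of crossingless matchings of $2n$ points. We use the following results of Lawson, Lipshitz and Sarkar, which lift Khovanov's tangle invariants \cite{Khov2}. The first three are from \cite{LLS23}. The fourth is from \cite{LLS22}, is reviewed in \cite{SW}, and is needed only in Section 5.

\begin{itemize}
\item[(P1)] There is a $q$-graded spectral category $\HH_n$ with object set $B_n$, whose $\pi_0$ is the arc ring. If $a$ and $b$ close up to $c$ circles, then $\HH_n(a,b)$ is a wedge of copies of $\Sph$ of graded rank $q^n(q+q^{-1})^c$. So it lies in $q$-degrees $0,\dots,2n$, and its degree $0$ part is $\Sph$ if $a=b$ and trivial otherwise.
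\item[(P2)] A tangle diagram $E$ from $2m$ to $2m'$ points gives a bimodule, and hence a colimit-preserving functor $F_E$ from graded $\HH_m$-modules to graded $\HH_{m'}$-modules. Composition of tangles corresponds to composition of functors. For $m=0$ put $\chi(E)=F_E(\Sph)$. For $a\in B_n$ this is the representable module $P_a$, and for a link it is the Khovanov homotopy type.
\item[(P3)] If $E$ has no crossings, its bimodule consists of wedges of copies of $\Sph$, and its $\pi_0$ is Khovanov's bimodule. If $E$ has one crossing, then up to an overall shift $F_E=\cof(F_{E'}\{1\}\to F_{E''})$. Here $E'$ and $E''$ are the two resolutions, and the map lifts the saddle map.
\item[(P4)] A crossingless tangle $E$ in a disc with two holes gives a functor $F_E(-,-)$ that preserves colimits in each variable. Inserting tangles $T_1,T_2$ into the holes gives $\chi(E(T_1,T_2))\simeq F_E(\chi(T_1),\chi(T_2))$.
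\end{itemize}

The conventions of these papers and of \cite{LS} differ by mirroring and by the sign of $j$. Our hypotheses are unchanged by mirroring, so this does not matter.

Suppose that $E$ is crossingless, and that attaching it to $a$ produces a matching $b$ and $c$ closed circles. We fix the overall $q$-shift of $F_E$, which depends only on $E$, so that
\begin{equation}\label{flat}
F_E(P_a)\simeq P_b\wedge(\Sph\{1\}\vee\Sph\{-1\})^{\wedge c}.
\end{equation}
To see this equivalence, note that it holds on $\pi_0$ by \cite{Khov2}. Choosing generators of $\pi_0$ gives a map from right to left, which is an equivalence because both sides consist of wedges of copies of $\Sph$. The same formula holds for $F_E(P_a,P_{a'})$ in (P4).

\subsection{The Splitting Lemma}

From now on, $R$ is a connective associative (that is, $\mathbb E_1$) ring spectrum, and $k=\pi_0R$ is a principal ideal domain. Put $\eps=0$ if $k$ is a field and $\eps=1$ otherwise. Fix $d\geq1$ such that
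\[\pi_iR=0\qquad\text{for }0<i<d.\]
A left $R$-module $V$ is \emph{finite} if it is built from finitely many cells $\Sigma^iR$. Its \emph{homology} is $H_i(V)=\pi_i(k\wedge_RV)$. A \emph{Moore module} is a finite module whose homology lies in a single degree.

Let $V$ be finite, with homology in degrees $[\alpha,\beta]$. By the Hurewicz theorem, $V$ is $\alpha$-connective and $\pi_\alpha V=H_\alpha(V)$. Realize a free resolution of this $k$-module, of length at most $\eps$, by cells of dimensions $\alpha$ and $\alpha+\eps$. This gives a cofiber sequence
\begin{equation}\label{bottom}
A\longrightarrow V\longrightarrow B
\end{equation}
in which $A$ is a Moore module, $H_\alpha(A)\cong H_\alpha(V)$, and $B$ has homology in $[\alpha+1,\beta]$. By induction, $V$ has a cell structure with cells of dimension at most $\beta+\eps$.

\begin{lemma}\label{gap}
Let $W$ and $V$ be finite, with homology in degrees $[\alpha,\beta]$ and $[\alpha',\beta']$ respectively. The map
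\[\pi_\sigma\Map_R(W,V)\longrightarrow\pi_\sigma\Map_k(k\wedge_RW,\,k\wedge_RV)\]
is injective for $\sigma<d+\alpha'-\beta-\eps$, and its target is zero for $\sigma>\beta'-\alpha$.
\end{lemma}
\begin{proof}
The fiber $I$ of $R\to k$ is $d$-connective. The fiber of the map of mapping spectra is $\Map_R(W,I\wedge_RV)$. Here $I\wedge_RV$ is $(d+\alpha')$-connective, and $W$ has cells of dimension at most $\beta+\eps$. This proves the first claim. The second holds because $k\wedge_RW$ is $\alpha$-connective and $k\wedge_RV$ has no homotopy above degree $\beta'$.
\end{proof}

\begin{lemma}[Splitting]\label{split}
Let $V$ be a finite $R$-module with homology in degrees $[\alpha,\alpha+w]$. If $d\geq w+\eps$, then $V$ is a wedge of Moore modules.
\end{lemma}
\begin{proof}
Consider the connecting map $\partial\in\pi_{-1}\Map_R(B,A)$ of (\ref{bottom}). Since $-1<d-w-\eps$, Lemma \ref{gap} shows that $\partial$ is detected in
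\[\pi_{-1}\Map_k(k\wedge_RB,\,k\wedge_RA)=\operatorname{Hom}_k(H_{\alpha+1}(B),H_\alpha(A)).\]
There it is the connecting homomorphism in homology, which is zero. So $V\simeq A\vee B$, and we conclude by induction on $w$.
\end{proof}

\section{The Setup}

\subsection{Notations and Bounding Lemmas}

We use the following terms.
\begin{itemize}
\item A \emph{module on $2n$ points} is a graded module over $R\wedge\HH_n$. The functors $F_E$ act on such modules.
\item A \emph{block} of \emph{index} $(a,j)$ is a module $P_a\{j\}\wedge V$, with $V$ a finite $R$-module. We have $F_E(P_a\{j\}\wedge V)\simeq F_E(P_a)\{j\}\wedge V$.
\item A module is \emph{finite} if it has a finite filtration whose subquotients are blocks. Finite modules are closed under cofibers and shifts.
\item If $M'\to M\to M''$ is a cofiber sequence, we call $M$ an \emph{extension} of $M'$ and $M''$, with submodule $M'$ and quotient $M''$.
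\end{itemize}
By the Yoneda lemma and (P1),
\begin{equation}\label{maps}
\Map\big(P_b\{j'\}\wedge W,\;P_a\{j\}\wedge V\big)\simeq\Map_R(W,V)^{\vee N}.
\end{equation}
Here $N=1$ if $(b,j')=(a,j)$. Otherwise $N$ is finite, and $N=0$ unless $1\leq j'-j\leq2n$.

\begin{lemma}\label{standard}
A finite module $M$ has a filtration with at most one block $P_a\{j\}\wedge V_{a,j}$ of each index, in which $j$ weakly increases from submodule to quotient. The groups $H_*(V_{a,j})$ depend only on $M$, and for each index they turn cofiber sequences into long exact sequences.
\end{lemma}
\begin{proof}
Consider two consecutive blocks in a filtration, with submodule of index $(a,j)$ and quotient of index $(b,j')$. If $j'\leq j$ and the indices differ, the extension splits by (\ref{maps}), so the blocks can be interchanged. If the indices agree, (\ref{maps}) shows that the extension is itself a block. Sorting and merging gives the filtration.

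Let $k_a$ be the right $R\wedge\HH_n$-module whose value is $k$ at $a$ in $q$-degree $0$, and zero elsewhere. It is obtained by passing to $\pi_0$ and killing the positive $q$-degrees. Tensoring $k_a$ with $P_b\{j\}\wedge V$ gives $(k\wedge_RV)\{j\}$ if $b=a$, and zero otherwise. So $H_*(V_{a,j})$ is the homotopy of the degree $j$ part of $k_a\wedge_{R\wedge\HH_n}M$, which is an exact functor of $M$.
\end{proof}

\begin{definition}
A finite module has \emph{range} $[r,s]$ if $H_i(V_{a,j})=0$ unless $r\leq i-j\leq s$. We abbreviate range $[r,r]$ to \emph{range $r$}, and write $\delta$ for the quantity $i-j$.
\end{definition}

Suspension raises the range by one, and $\{1\}$ lowers it by one. An extension of two modules of range $[r,s]$ has range $[r,s]$.

The elementary tangles are cups, caps and single crossings. Fix two adjacent points, write $F_\cup$ and $F_\cap$ for the functors of the cup and cap there, and put $U=F_\cup F_\cap$. By (P2) and (P3), the two crossings at these points give, up to overall shifts, the functors
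\[F^+=\cof(\id\{1\}\to U),\qquad F^-=\cof(U\{1\}\to\id).\]

\begin{lemma}\label{bounds}
All of these functors preserve finite modules, and $F_\cup$ preserves range. If $G$ has range $r$, then $F_\cap G$, $F^+G$ and $F^-G$ have ranges $[r-1,r+1]$, $[r,r+1]$ and $[r-1,r]$ respectively.
\end{lemma}
\begin{proof}
By Lemma \ref{standard} we need only treat blocks. So it is enough to show that the image of each $P_a$ is built from modules $\Sigma^iP_b\{j\}$, with $i-j$ in $[0,0]$, $[-1,1]$, $[0,1]$ or $[-1,0]$ in the four cases. For cups and caps this is (\ref{flat}).

If $a$ does not join the two points, then $UP_a\simeq P_b$ for some $b$. So $F^+P_a$ is built from $P_b$ and $\Sigma P_a\{1\}$, and $F^-P_a$ from $P_a$ and $\Sigma P_b\{1\}$. All of these have $i-j=0$.

If $a$ joins the two points, then $UP_a\simeq P_a\{1\}\vee P_a\{-1\}$, according to the label $X$ or $1$ on the new circle. On $\pi_0$ the map $P_a\{1\}\to UP_a$ is comultiplication, so its component in $P_a\{1\}$ is an equivalence. Hence $F^+P_a\simeq P_a\{-1\}$. Likewise the multiplication $UP_a\{1\}\to P_a$ is an equivalence on the summand labelled $1$. Hence $F^-P_a\simeq\Sigma P_a\{2\}$.
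\end{proof}

\subsection{The Main Strategy}

\begin{definition}
A \emph{$w$-filtration} of $M$ is a sequence of finite modules
\[\cdots\longrightarrow M_{\geq r+1}\longrightarrow M_{\geq r}\longrightarrow\cdots,\]
zero for $r\gg0$ and equal to $M$ for $r\ll0$, such that each \emph{layer} $G_r=\cof(M_{\geq r+1}\to M_{\geq r})$ has range $[r,r+w]$. We call $M$ \emph{layered} if it has a $0$-filtration.
\end{definition}

Being layered is unaffected by overall shifts. The direction of the filtration is essential: large values of $\delta$ form the submodules. This is opposite to a skeletal filtration, and a spectrum that has both filtrations splits.

\begin{lemma}\label{closed}
If $M$ is a layered module on $0$ points, then in each $q$-degree $M$ is a wedge of Moore modules.
\end{lemma}
\begin{proof}
Work in $q$-degree $j$. The layer $G_r$ is a Moore module of degree $r+j$, so it has cells of dimension at most $r+j+1$. The module $\Sigma M_{\geq r+1}$ is $(r+j+2)$-connective. So the connecting map $G_r\to\Sigma M_{\geq r+1}$ is null for every $r$.
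\end{proof}

Our plan is to show that cups, caps and crossings preserve layered modules. Each of them turns a $0$-filtration into a $w$-filtration with $w\leq2$, and we must sharpen this back to a $0$-filtration. We only ever need to cut one layer at a time, which is why the length of the tangle plays no role. The next example shows what can go wrong.

\begin{example}\label{sharp}
Let $p$ be odd and $R=\Sph_{(p)}$, so that $d=2p-3$. Let $x\in\pi_0\HH_n(a,a)$ be the generator in the top $q$-degree $2n$, and let $\alpha_1\in\pi_{2p-3}R$ be a generator. Put
\[M=\cof\big(\alpha_1x:\Sigma^{2p-3}P_a\{2n\}\wedge R\longrightarrow P_a\wedge R\big).\]
The two cells have $\delta=0$ and $\delta=2p-2-2n$. Capping $M$ off with the mirror image of $a$ gives, in one $q$-degree, the cofiber of $\alpha_1$, on which $P^1\neq0$. When $n=p-1$, the module $M$ has range $0$ and is therefore layered. So caps do not preserve layered modules in this case, and the condition $p\geq n+2$ cannot be weakened at the level of modules.
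\end{example}

\section{The Main Result For Links of Bounded Trunk}

\begin{lemma}[Cutting]\label{cut}
Let $M$ be a finite module on $2n$ points, of range $[r,r+w]$, and suppose that $d\geq2n+w+\eps$. For each $s$ there is a cofiber sequence of finite modules $M'\to M\to M''$ in which $M'$ has range $[s,r+w]$ and $M''$ has range $[r,s-1]$.
\end{lemma}
\begin{proof}
We may assume $r<s\leq r+w$. We induct on the number of non-zero blocks in Lemma \ref{standard}. Let $A=P_a\{j\}\wedge V$ be the first block, and let $B=\cof(A\to M)$. Both have range $[r,r+w]$. Every index $(b,j')$ occurring in $B$ has $j'\geq j$ and differs from $(a,j)$.

By Lemma \ref{split}, $V\simeq V'\vee V''$, where $V'$ has homology in $[s+j,r+w+j]$ and $V''$ has homology in $[r+j,s-1+j]$. Write $A\simeq A'\vee A''$ accordingly. By induction, $B$ can be cut as $B'\to B\to B''$. In the long exact sequences of Lemma \ref{standard}, the groups of $B'$ inject into those of $B$. So every index occurring in $B'$ occurs in $B$.

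We claim that $\pi_{-1}\Map(B',A'')=0$. It suffices to check this for each block $P_b\{j'\}\wedge W$ of $B'$. Put $e=j'-j$. By (\ref{maps}) we may assume $1\leq e\leq2n$, and we must show that $\pi_{-1}\Map_R(W,V'')=0$. The homology of $W$ lies in $[s+j',r+w+j']$. So Lemma \ref{gap} gives $\pi_\sigma\Map_R(W,V'')=0$ for
\[-1-e<\sigma<d-w-e-\eps.\]
The value $\sigma=-1$ satisfies the first inequality because $e\geq1$, and the second because $e\leq2n$. This proves the claim.

Now $M$ is the cofiber of a map $\Sigma^{-1}B\to A$. By the claim, its restriction to $\Sigma^{-1}B'$ factors through $A'$. Put $M'=\cof(\Sigma^{-1}B'\to A')$, and let $M''$ be the cofiber of the induced map $M'\to M$. Then $M'$ is an extension of $A'$ and $B'$, and $M''$ is an extension of $A''$ and $B''$. Both have the required range.
\end{proof}

\begin{lemma}[Regrouping]\label{regroup}
Let $M$ be a module on $2n$ points with a $w$-filtration, where $w\geq1$.
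\begin{enumerate}
\item Suppose that each layer fits in a cofiber sequence of finite modules $G_r'\to G_r\to G_r''$, where $G_r'$ has range $r+w$ and $G_r''$ has range $[r,r+w-1]$. Then $M$ has a $(w-1)$-filtration.
\item If $d\geq2n+w+\eps$, then $M$ is layered.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde M_{\geq r}$ be the fiber of $M_{\geq r-1}\to G''_{r-1}$. There are maps
\[\tilde M_{\geq r+1}\longrightarrow M_{\geq r}\longrightarrow\tilde M_{\geq r}\]
with cofibers $G''_r$ and $G'_{r-1}$. Both have range $[r,r+w-1]$, so the $\tilde M_{\geq r}$ form a $(w-1)$-filtration. This proves (1). For (2), apply Lemma \ref{cut} and (1) alternately, $w$ times.
\end{proof}

\begin{lemma}\label{step}
Suppose that $d\geq2n+\eps$. If $E$ is an elementary tangle with at most $2n$ points at each end, then $F_E$ preserves layered modules.
\end{lemma}
\begin{proof}
Apply $F_E$ to a $0$-filtration, and use Lemma \ref{bounds}. For a cup we get a $0$-filtration. For a cap we get, after reindexing, a $2$-filtration on at most $2n-2$ points, and Lemma \ref{regroup}(2) applies.

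For a crossing we get, after reindexing, a $1$-filtration. By Lemma \ref{regroup}(1), it is enough to cut $F^\pm G$ into its two values of $\delta$ whenever $G$ has range $r$. Put $N=F_\cap G$, so that $UG=F_\cup N$. The module $N$ has range $[r-1,r+1]$ and lives on at most $2n-2$ points, so Lemma \ref{cut} applies to it.

For $F^+$, cut $N$ as $N'\to N\to N''$, with $N'$ of range $r+1$ and $N''$ of range $[r-1,r]$. Let $Z$ be the cofiber of the composite
\[F_\cup N'\longrightarrow UG\longrightarrow F^+G.\]
Then $Z$ is an extension of $F^+G$ and $\Sigma F_\cup N'$, so it has $\delta\geq r$. By the octahedral axiom it is also an extension of $F_\cup N''$ and $\Sigma G\{1\}$, so it has $\delta\leq r$. Thus $F_\cup N'\to F^+G\to Z$ is the required cut.

For $F^-$, cut $N$ instead with $N'$ of range $[r,r+1]$ and $N''$ of range $r-1$. Then $Y=\Sigma F_\cup N''\{1\}$ has range $r-1$. Let $Z$ be the fiber of the composite
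\[F^-G\longrightarrow\Sigma UG\{1\}\longrightarrow Y.\]
Then $Z$ is an extension of $\Sigma^{-1}Y$ and $F^-G$, so it has $\delta\leq r$. It is also an extension of $G$ and $\Sigma F_\cup N'\{1\}$, so it has $\delta\geq r$. Thus $Z\to F^-G\to Y$ is the required cut.
\end{proof}

\begin{theorem}\label{general}
Let $L$ be a link of trunk at most $2n$, and suppose that $d\geq2n+\eps$. Then $R\wedge\chi^j(L)$ is a wedge of Moore modules for every $j$.
\end{theorem}
\begin{proof}
A generic projection of a suitable Morse position writes $L$ as a composite of elementary tangles, each with at most $2n$ points at each end. The module $R$ on $0$ points is layered. By (P2) and Lemma \ref{step}, so is $R\wedge\chi(L)$. Now apply Lemma \ref{closed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $R=\Sph[1/(n+1)!]$, so that $\eps=1$. By Serre's theorem, the positive stable stems are finite, and have no $p$-torsion below degree $2p-3$. The primes that are not inverted satisfy $p\geq n+2$, so we may take $d=2n+1$. Hence Theorem \ref{general} applies. A Moore module is the cofiber of a matrix over $k$ between wedges of spheres of one dimension. By Smith normal form it is a wedge of spheres and two-cell Moore spectra, and these can be read off from the cohomology.
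\end{proof}

\begin{proof}[Proof of Theorem \ref{morava}]
Put $X=\chi^j(L)$. We use two associative ring spectra with $k=\F_p$ and $d=2p^h-2$. The hypothesis $p^h>n$ says exactly that $d\geq2n$. Over a field, a wedge of Moore modules is free.

For (1), take $R=k(h)$. It is associative \cite{Ang}, with homotopy ring $\F_p[v_h]$ and $|v_h|=2p^h-2$. By Theorem \ref{general}, $k(h)\wedge X$ is free on a basis of $H_*(X;\F_p)$. Taking module maps into $K(h)$ gives the formula.

For (2), take the associative Thom spectrum $R=y(h)$ of \cite{MRS}. It has $\pi_0=\F_p$. The map $y(h)\to H\F_p$ identifies its mod $p$ homology with the subalgebra $C$ of the dual Steenrod algebra generated by the Milnor generators of degree at most $2p^h-2$. The first class missing from $C$ has degree $2p^h-1$, so $\pi_iy(h)=0$ for $0<i<2p^h-2$.

By Theorem \ref{general}, $y(h)\wedge X$ is free, so $y(h)_*X\to H_*(X;\F_p)$ is onto. It follows that the coaction on $H_*(X;\F_p)$ takes values in $C\otimes H_*(X;\F_p)$. Since $C$ is closed under conjugation, left and right conventions do not affect this statement. Any operation that pairs trivially with $C$ therefore acts as zero, and this includes the stated basis elements. Finally, $Q_i$ is dual to the generator of degree $2p^i-1$.
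\end{proof}

\section{The Main Result For Tree-like Diagrams}

The same argument works when a diagram is assembled along a tree instead of a line.

\begin{definition}
A \emph{decomposition of width $w$} of a diagram $D\subset S^2$ is a non-empty finite family of disjoint circles, each meeting $D$ transversely in at most $w$ points, that cuts $S^2$ into discs and pairs of pants. We require that each disc contain a single crossing or a single arc. We also require that $D$ meet each pair of pants in disjoint arcs, each joining two different boundary circles.
\end{definition}

Arborescent links have diagrams with decompositions of width $4$. For the relation between such decompositions and the tree-width of a diagram, see \cite{dMPSS}.

\begin{theorem}\label{tree}
Suppose that $L$ has a diagram with a decomposition of width $w$. Then $\chi(L)_{(p)}$ is a wedge of Moore spectra for every prime $p$ with $4p\geq3w+10$.
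\end{theorem}
\begin{proof}
Take $R=\Sph_{(p)}$, so that $\eps=1$ and $d=2p-3\geq\frac32w+2$. Double one of the circles, and remove a small disc disjoint from $D$ between the two copies. Now $D$ is built from its discs by repeatedly inserting two tangles into a pair of pants, and the last outer boundary has no points. The module of an arc or of a single crossing has range $0$ up to a shift, so it is layered. By (P4) and Lemma \ref{closed}, it suffices to show that $F=F_E$ takes pairs of layered modules to layered modules, for each pair of pants $E$.

Let $E$ have $w_1$ and $w_2$ points on its inner circles and $w_0$ points on its outer circle. Let $c$ be the number of arcs joining the inner circles. Then
\[w_0+c=\tfrac12(w_0+w_1+w_2)\leq\tfrac32w.\]
Inserting two matchings closes at most $\lfloor c/2\rfloor$ circles. A smash product of $p$-local Moore spectra of degrees $\alpha$ and $\alpha'$ has homology in degrees $\alpha+\alpha'$ and $\alpha+\alpha'+1$. So by Lemma \ref{standard} and (\ref{flat}), if $G$ has range $r$ and $G'$ has range $s$, then $F(G,G')$ has range
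\[\big[\,r+s-\lfloor c/2\rfloor,\;r+s+\lfloor c/2\rfloor+1\,\big].\]

Let $M$ and $M'$ be layered, with layers $G_r$ and $G'_s$. Filter $F(M,M')$ by the colimits of the $F(M_{\geq r},M'_{\geq s})$ over $r+s\geq t$. The layers are $\bigvee_{r+s=t}F(G_r,G'_s)$. After reindexing, this is a $(c+1)$-filtration on $w_0$ points. Since $d\geq w_0+(c+1)+\eps$, Lemma \ref{regroup}(2) shows that $F(M,M')$ is layered.
\end{proof}

\section{The Thresholds Must Grow}

This section is independent of the previous ones. Its purpose is to show that the operations in Corollary \ref{bridge} do occur.

\begin{proposition}\label{examples}
For each prime $p$ and each $h\geq1$, there is a knot on whose mod $p$ Khovanov homology $Q_h\neq0$ and, if $p$ is odd, $P^1\neq0$.
\end{proposition}

An \emph{arc diagram} $\A$ is a finite set of disjoint semicircles in the upper and lower half-planes, with endpoints on the real axis. Its graph $G(\A)$ has the arcs as vertices, two being adjacent when their endpoints alternate. Close the axis into a circle, and replace each arc by a crossing whose $0$-resolution restores the circle. The lowest $q$-degree of the spectrum of this link diagram is, up to a shift, the independence complex $I(G(\A))$ \cite{GMS,CMS}.

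Write $N(v)$ for the set of neighbors of a vertex $v$, and $N[v]=N(v)\cup\{v\}$. We use these standard facts; see \cite[Section 3.1]{PS}.
\begin{itemize}
\item[(I1)] A graph with an isolated vertex has contractible independence complex. If $I(G-N[v])$ is contractible, then $I(G)\simeq I(G-v)$. In particular this holds if $N(u)\subset N(v)$ for some $u\neq v$.
\item[(I2)] If some vertex has $v$ as its only neighbor, then $I(G)\simeq\Sigma I(G-N[v])$.
\item[(I3)] Suppose that a path of three edges has inner vertices of degree two and distinct non-adjacent ends. If $G'$ results from contracting it to a vertex, then $I(G)\simeq\Sigma I(G')$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{examples}]
The operations are non-zero on a lens space for $\Z/p$ of large dimension. Let $K$ be a triangulation of it, with facets $F_1,\dots,F_T$. Let $G_K$ be the bipartite graph on the vertices of $K$ and new vertices $y_1,\dots,y_T$, in which $y_t$ is adjacent to the vertices outside $F_t$. Then $I(G_K)\simeq\Sigma K$ \cite{NR}. We build an arc diagram whose complex is an iterated suspension of $I(G_K)$, treating the vertices of $K$ one at a time.

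At each stage the diagram contains disjoint \emph{bundles} $Y_1,\dots,Y_T$ of upper arcs, such that no arc outside $Y_t$ spans an interval containing an arc of $Y_t$. Initially each bundle is a single arc, and these span disjoint intervals. Given a graph $Z$ with subsets $Z_1,\dots,Z_T$, let $G(\A)+Z$ be the disjoint union of the two graphs, with all edges between $Y_t$ and $Z_t$ added.

\emph{The step for a vertex $x$.} Call the arcs of $Y_t$ \emph{marked} if $x\notin F_t$. Number the endpoints of $\A$ as $1,\dots,m$ from left to right. The new diagram $\A'$ has the following arcs.
\begin{itemize}
\item For $0\leq s\leq12m+12$, an arc $u_s$ over $[s-\frac23,s+\frac23]$, lower for even $s$ and upper for odd $s$. These form a path in $G(\A')$.
\item For each marked arc with endpoints $i<l$, an upper arc from $12i$ to $12l$.
\item For each unmarked arc $v$ with endpoints $i<l$, two arcs on the same side as $v$. Put $\theta=0$ if $v$ is upper and $\theta=1$ if it is lower, and put $b=12i+4+\theta$ and $c=12l+4+\theta$. The arc $v''$ runs from $b$ to $c$, and the arc $v'$ from $b-4$ to $c+4$.
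\end{itemize}
These arcs are disjoint. An arc with integer endpoints $s,s'$ is adjacent to $u_s$ and $u_{s'}$, and to no other vertex of the path. Arcs that come from different arcs of $\A$ alternate or nest exactly when the originals do. The new bundles consist of the arcs coming from the old ones.

\emph{Claim.} For every $Z$, the complex $I(G(\A')+Z)$ is an iterated suspension of $I(G(\A)+(Z\sqcup\{x\}))$, where $x$ is added to $Z_t$ when $x\notin F_t$.

We first replace each pair $v',v''$ by a single vertex $v$ with no neighbors on the path, treating shorter arcs first. Let $G$ be the current graph. The vertices $v'$ and $v''$ have the same set $N$ of neighbors off the path. Any arc with an endpoint between those of $v$ either alternates with $v$, and so lies in $N$, or is nested inside $v$. In the second case it is unmarked, and has already been detached from the path. Thus in $G-N$ the only vertices off the path that are attached to $u_{b-4},\dots,u_{c+4}$ are $v'$ and $v''$.

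We show that $I(G-N)$ is contractible. Since $3$ divides $c-b$, we can use (I3) to contract $u_b,\dots,u_c$ to one vertex. This vertex is the only neighbor of $v''$, so (I2) removes it together with $v''$, $u_{b-1}$ and $u_{c+1}$. Now $u_{b-2}$ and $u_{c+2}$ are leaves, and two more uses of (I2) remove $u_{b-4}$ and $u_{c+4}$. This leaves $v'$ isolated, as required.

By (I1) we may therefore add to $G$ a new vertex $v$ with neighbor set $N$, and then delete $v'$ and $v''$, without changing the homotopy type. After all pairs are treated, only marked arcs are attached to the path, and only at multiples of $12$. By (I3) the path contracts to a single vertex $x$, adjacent to all marked arcs. This proves the claim.

Perform the step for every vertex of $K$. Applying the claim in reverse order, starting from $Z=\emptyset$, shows that the final complex is an iterated suspension of $I(G_K)$. So the operations are non-zero for the corresponding link.

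If this link has several components, then some crossing involves two of them, because the diagram is connected. Replace its arc by two parallel arcs. This joins the two components, and by (I1) it does not change the homotopy type. Repeating gives a knot.
\end{proof}

\section{The Limit $\chi(T(n,\infty))$ and Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{torus}]
The link $T(n,m)$ is a closed $n$-braid, so its trunk is at most $2n$. By \cite[Theorem 1.1 and Section 7]{Wil}, for each $j$ we have
\[\chi^j(T(n,\infty))\simeq\chi^{j+m(n-1)}(T(n,m))\]
for all large $m$. So both theorems pass to the limit, one $q$-degree at a time.
\end{proof}

The conjecture of \cite{GOR} predicts that $H_*(\chi(T(n,\infty)))$ is the homology of the Koszul complex
\[\Z[x_0,\dots,x_{n-1}]\otimes\Lambda[\xi_0,\dots,\xi_{n-1}],\qquad\xi_l\longmapsto\sum_{i=0}^lx_ix_{l-i}.\]
By Corollary \ref{torus}, after inverting $(n+1)!$ this is equivalent to the statement that $\chi(T(n,\infty))$ is the wedge of Moore spectra on that homology. So any part of Willis's question that goes beyond homology lies at the primes $p\leq n+1$.

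\begin{proof}[Proof of Corollary \ref{bridge}]
Let $L$ have trunk $2n$. Its bridge number is at least $n$.

(1) For odd $p$, the operation $P^1$ vanishes on a wedge of Moore spectra. So Theorem \ref{main} forces $p\leq n+1$.

(2) Suppose that $p^h>n$. Then $Q_h=0$ by Theorem \ref{morava}(2). If $Y$ is a non-trivial wedge summand of $\chi(L)_{(p)}$, then $k(h)_*Y$ is a non-zero summand of a free $\F_p[v_h]$-module by Theorem \ref{morava}(1). Inverting $v_h$ gives $K(h)_*Y\neq0$. So either hypothesis forces $n\geq p^h$.

(3) This is clear for $m<4$. Otherwise choose $h\geq1$ with $2^{h+1}\leq m<2^{h+2}$. The generator $z\in H^1(\R P^m;\F_2)$ satisfies $Q_hz=z^{2^{h+1}}\neq0$. By (2), the trunk is at least $2^{h+1}>m/2$.
\end{proof}

\end{document}
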